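\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\title{Hill-climbing on random graphs: the planted bisection case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bin}{\mathrm{Bin}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
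\maketitle

\begin{abstract}
We analyse hill-climbing for the minimum bisection problem on the planted bisection model $G(n,p,r)$. At every step of this process, two random vertices exchange sides if this makes the cut smaller. We prove that from a random start it finds the planted bisection with high probability, in about $n^2$ steps, if $p$ is bounded away from $1$ and $(p-r)\sqrt{n/p}\ge(\log n)^C$. This condition is best possible up to the value of the constant $C$, and the result answers a question asked by Jerrum and Sorkin in 1993.
\end{abstract}

\section{Hill-climbing on a graph}

Let $G$ be a graph on $V=\{1,\ldots,n\}$, where $n$ is even. A \emph{bisection} is a vector $x\in\{-1,1\}^V$ whose entries sum to zero. We call $x(u)$ the \emph{side} of $u$, and write $\cut(x)$ for the number of edges between the two sides. The \emph{gain} of two vertices on opposite sides is the amount by which the cut decreases when they are swapped.

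The process we consider produces bisections $X_0,X_1,\ldots$, where $X_0$ is uniformly random. At step $t\ge1$ two vertices $u_t,v_t$ are \emph{proposed}, independently and uniformly at random. If they are on the same side, nothing happens. Otherwise they are swapped with probability $\varphi(\gamma)$, where $\gamma$ is their gain. Here $\varphi:\mathbb Z\to[0,1]$ is a non-decreasing function such that
\begin{equation}\label{eq:phi}
\varphi(\gamma)\ge 1/2\quad\mbox{and}\quad\varphi(-\gamma)=e^{-\gamma/T}\varphi(\gamma)\qquad\mbox{for all }\gamma\ge1,
\end{equation}
where $T\ge0$ is the \emph{temperature} and $e^{-\gamma/0}=0$. Our main interest is in \emph{hill-climbing}, where $T=0$ and every swap of positive gain is carried out. (The value $\varphi(0)$ is then arbitrary.) For $T>0$, the choice $\varphi(\gamma)=\min\{1,e^{\gamma/T}\}$ gives the Metropolis algorithm.

Heuristics that improve a bisection by exchanging vertices have been in use at least since the work of Kernighan and Lin~\cite{KL}, and an extensive experimental study can be found in~\cite{JAMS}. Their standard theoretical benchmark is the \emph{planted bisection model} $G(n,p,r)$, which originates in~\cite{BCLS,Bop,DF}. One fixes a bisection $\sigma$, and we call $\sigma_u$ the \emph{type} of $u$. Vertices of equal types are joined with probability $p$, and vertices of different types with probability $r<p$, all independently. The task is to find $\pm\sigma$ from the graph.

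It is well understood when this is possible. Boppana~\cite{Bop} gave an algorithm based on eigenvalues. Condon and Karp~\cite{CK} gave a linear-time algorithm for $p-r\ge n^{-1/2+\eps}$, which builds a partition greedily and so amplifies a small random imbalance. The exact threshold was found by Abbe, Bandeira and Hall~\cite{ABH} and by Mossel, Neeman and Sly~\cite{MNS}. For $p$ bounded away from $1$, it lies where $(p-r)\sqrt{n/p}$ has order $\sqrt{\log n}$.

Much less is known about the process above. Jerrum and Sorkin~\cite{JS93,JS98} took $p-r=\Theta(n^{\Delta-2})$, and proved that for $\Delta>11/6$ the Metropolis algorithm at a suitable positive temperature finds $\pm\sigma$ in $O(n^{2+\eps})$ steps. They pointed out that the natural limit is $\Delta=3/2$, and they left open whether hill-climbing solves the same problem. Juels~\cite{Juels} showed that it does so with constant probability when $\Delta=2$. Carson and Impagliazzo~\cite{CI} proved that randomised hill-climbing succeeds when $p-r\ge n^{-1/4+\eps}$, that is, for $\Delta>7/4$. As far as we know, this has remained the best bound for the process. In the same paper they designed a different hill-climbing procedure, which works when $p-r$ exceeds $n^{-1/2}$ by a polylogarithmic factor.

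More recently, Liu, Mohanty, Raghavendra, Rajaraman and Wu~\cite{LMRRW} showed that Glauber dynamics on a sparse block model reaches a constant correlation with $\sigma$. Their argument uses functional inequalities that hold when the temperature is high compared with the noise in the graph (see~\cite{BBD} for such inequalities for swap dynamics). These are not available at temperature zero, where the process cannot leave a strict local minimum.

Hill-climbing is a balanced and asynchronous relative of majority dynamics, since a vertex tends to move to the side that holds most of its neighbours. On $G(n,p)$, majority dynamics from a random start reaches unanimity for $np\gg n^{1/2}$ by a theorem of Fountoulakis, Kang and Makai~\cite{FKM}, and for $np\ge n^{\eps}$ by a theorem of Goel and Sah~\cite{GS}. Chellig and Fountoulakis~\cite{CF} treated more than two states, and we borrow the plan of their proof. By anti-concentration, the initial state has an imbalance of order $\sqrt n$. Local estimates for the number of neighbours of a vertex turn this into a small bias in the decision of that vertex. Once the imbalance has grown, a property that holds for all partitions simultaneously finishes the argument.

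\subsection{Results}
We show that hill-climbing succeeds for every $\Delta>3/2$, and in sparse graphs as well. An event occurs \emph{a.a.s.} if its probability tends to $1$ as $n\to\infty$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Suppose that $0\le r<p$, that $\limsup_{n\to\infty}p<1$ and that
\begin{equation}\label{eq:snr}
(p-r)\sqrt{n/p}\ \ge\ (\log n)^C .
\end{equation}
Let $\omega=\omega(n)\to\infty$. Then a.a.s. $\sigma$ and $-\sigma$ are the only minimum bisections of $G(n,p,r)$, and hill-climbing reaches one of them within $\omega n^2$ steps. The same holds for every non-decreasing rule $\varphi$ that satisfies~\eqref{eq:phi} with $0\le T\le\sqrt{np}$.
\end{theorem}

By~\cite{ABH,MNS}, no algorithm succeeds if the left-hand side of~\eqref{eq:snr} is $o(\sqrt{\log n})$. The number of steps is also optimal, because the last swap is proposed with probability $2/n^2$. The range of temperatures includes $T=1/\log\frac{p(1-r)}{r(1-p)}$, at which the stationary distribution is the posterior distribution of a uniformly random $\sigma$.

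\subsection{An outline of the argument}
We follow the \emph{overlap} $M_t=\ip{X_t}{\sigma}$. Let $\lambda$ be half of the left-hand side of~\eqref{eq:snr}.
\begin{enumerate}
\item Initially $|M_0|$ has order $\sqrt n$. The main task is to show that it grows to order $n/\lambda$ within the first $N\approx n\log^2n/\lambda$ steps (Lemma~\ref{lem:escape}).
\item A step whose two vertices appear in no other step multiplies the overlap by $1+\Omega(\lambda/n)$ on average (Lemma~\ref{lem:drift}).
\item About $N^2/n$ vertices are proposed more than once, and their edges have already influenced the process when they return. Their number exceeds $\sqrt n$ once $\lambda<n^{1/4}$, so they cannot be treated as an error term. We show instead that the entire record of the process says very little about the type of any given vertex. Their contributions to the overlap therefore nearly cancel (Corollary~\ref{cor:repeat}).
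\item Both of these facts come from one formula (Lemma~\ref{lem:diff}). The proposed pairs form a forest. Because of this, the effect of adding an edge can be cancelled \emph{exactly}, by adjusting a few degrees into the set of vertices that are never proposed. Hence we never have to follow how a perturbation spreads. The formula has a remainder of the same form as the sums it is used to bound, and in Lemma~\ref{lem:boot} we make this remainder small by iteration.
\item Once the overlap is a large multiple of $n/\lambda$, a spectral bound controls all bisections at once, and the process descends to $\pm\sigma$ (Section~\ref{sec:after}).
\end{enumerate}
Lemma~\ref{lem:diff} combines Russo's formula with a discrete integration by parts. The deduction of concentration from one-coordinate conditional laws in Lemma~\ref{lem:switch} is a switching argument, similar in spirit to Chatterjee's use of Stein's method~\cite{Cha}.

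\subsection{Notation and standard estimates}
We set
\[
q=\frac{p+r}2,\qquad \delta=\frac{p-r}2,\qquad d=np,\qquad \lambda=\frac{\delta n}{\sqrt d}.
\]
Thus $uv$ is an edge with probability $q+\delta\sigma_u\sigma_v$, and $2\lambda\le\sqrt d\le\sqrt n$. Throughout, $n$ is large, and implicit constants may depend on $\limsup p$.

We write $\Ot(f)$ for a quantity of absolute value at most $f\cdot(\log n)^{c}$, where $c$ is an absolute constant that does not depend on $C$. Only finitely many such exponents occur. We take $C$ so large that all these powers of $\log n$, as well as $\log^{2}n$, are at most $\lambda^{1/10}$. A quantity is \emph{negligible}, written $\negl$, if its absolute value is at most $\exp(-\Omega(\log^4n))$. It stays negligible when multiplied by $n^{O(\log n)}$. All estimates are uniform in the vertices, times and test functions involved.

Besides the Azuma--Hoeffding inequality, we use Bernstein's inequality: a sum $\Xi$ of independent centred random variables, each at most $b$ in absolute value, satisfies
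\begin{equation}\label{eq:bern}
\Pp(|\Xi|\ge s)\le2\exp\left(-\frac{s^2}{2\mathrm{Var}(\Xi)+2bs/3}\right).
\end{equation}
Let $A$ be the adjacency matrix and $Z=A-\E[A\mid\sigma]$. The entries of $Z$ above the diagonal are independent, centred, bounded by $1$ and of variance at most $p$. For such a matrix and $d\ge\log n$, the bound of Bandeira and van Handel~\cite[Corollary 3.12 and Remark 3.13]{BvH} gives an absolute constant $C_0\geq 1$ such that the operator norm satisfies
\begin{equation}\label{eq:spec}
\Pp\big(\|Z\|>C_0\sqrt d\,\big)\le e^{-d}.
\end{equation}
For every bisection $x$ we have
\begin{equation}\label{eq:field}
Ax=\delta\ip{x}{\sigma}\sigma-px+Zx .
\end{equation}
Both \eqref{eq:spec} and \eqref{eq:field} hold for every $\sigma\in\{-1,1\}^V$, balanced or not. Finally, we put $C_1=10^4C_0$ and
\[
L_0=\frac{\sqrt n}{\log n},\qquad L_1=\frac{C_1n}{\lambda}=\frac{C_1\sqrt d}{\delta},\qquad N=\left\lceil\frac{n\log^2n}{\lambda}\right\rceil .
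\]
Note that $\delta N/\sqrt d=O(\log^2n)$ and $\sqrt N\log^2n=o(L_0)$.

\section{The initial bisection and the proposed pairs}

This section and the next are devoted to the following statement.

\begin{lemma}\label{lem:escape}
A.a.s. $|M_t|\ge L_1$ for some $t\le N$.
\end{lemma}

\subsection{The graph of proposals}
Let $H$ be the multigraph with edges $u_tv_t$ for $t\le N$, and let $W$ be the set of their endpoints. A step $t\le N$ is \emph{fresh} if $u_tv_t$ is an isolated edge of $H$ and $X_0(u_t)\ne X_0(v_t)$. Let $W_2$ be the set of vertices in components of $H$ with at least two edges. A vertex that moves by time $N$ belongs either to a fresh step or to $W_2$.

\begin{claim}\label{clm:forest}
A.a.s. $H$ is a forest (without loops or repeated edges) whose components have at most $\log n$ vertices, there are at least $N/3$ fresh steps, and $|W_2|\le N^2\log n/n=\Ot(n/\lambda^2)$.
\end{claim}
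\begin{proof}
A given pair is proposed at a given step with probability at most $2/n^2$. So the expected number of cycles of length $\ell\ge1$ is at most $(2N/n)^\ell$. The expected number of subtrees on $\ell$ vertices is at most $\binom n\ell\ell^{\ell-2}(2N/n^2)^{\ell-1}\le en(2eN/n)^{\ell-1}$. As $N=o(n)$, the first assertion follows. The expected number of steps that share a vertex with another step is at most $4N^2/n=o(N)$, and the number of steps with $X_0(u_t)\ne X_0(v_t)$ has distribution $\bin(N,1/2)$. Markov's inequality and~\eqref{eq:bern} give the other two assertions.
\end{proof}

Until the end of Section~\ref{sec:growth} we fix $X_0$ and a sequence of $N$ proposals as in Claim~\ref{clm:forest}.

\subsection{Anti-concentration and independent types}
By symmetry, we may take $\sigma$ to be a uniformly random bisection. Then $(M_0+n)/4$ is hypergeometric, and by Stirling's formula it takes any given value with probability $O(n^{-1/2})$. Hence
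\[
\Pp(|M_0|<L_0)=O(1/\log n).
\]
From now until the end of Section~\ref{sec:growth}, we let the types be \emph{independent} uniform signs instead. These form a bisection with probability $\Theta(n^{-1/2})$, and the model does not change when $\sigma$ is replaced by $-\sigma$. So Lemma~\ref{lem:escape} will follow once we prove that, with independent types,
\begin{equation}\label{eq:goal}
\Pp\big(M_0\ge L_0\mbox{ and }\Mb_N<L_1\big)=\negl,\qquad\mbox{where }\Mb_t=\max_{s\le t}|M_s| .
\end{equation}

We condition on the types outside $W$. Discarding an event of negligible probability, we assume that on each side of $X_0$ the numbers of vertices of the two types in $V\setminus W$ differ by at most $\sqrt n\log^2n$. On each side, we form as many disjoint pairs of vertices of $V\setminus W$ with opposite types as we can. This gives $n_+$ and $n_-$ pairs on the two sides, with $n_\pm\ge n/5$. Let $Y\supseteq W$ be the set of all unpaired vertices, so that $|Y\setminus W|\le2\sqrt n\log^2n$.

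\subsection{The record of the process}
For $w\in W$, the paired vertices contribute the same amount to $(AX_t)_w$ at all times $t\le N$. Whatever the type of $w$, this contribution is distributed as
\[
\bin(n_+,p)+\bin(n_+,r)-\bin(n_-,p)-\bin(n_-,r),
\]
with independent terms. With $\kappa=\lfloor n/10\rfloor$, we may thus write it as $\xi_w+\xi'_w+\xi''_w$, where $\xi_w,\xi'_w\sim\bin(\kappa,p)$. These $3|W|$ variables are independent of each other, of the types in $W$, and of the edges inside $Y$.

Let $\chi_t$ be the vector with entry $1$ at $v_t$, entry $-1$ at $u_t$, and $0$ elsewhere. Set
\begin{equation}\label{eq:Q}
\begin{split}
Q_t&=\sum_{z\ne u_t,v_t}(A_{v_tz}-A_{u_tz})X_{t-1}(z)\\
&=\ip{\chi_t}{\xi+\xi'+\xi''}+\sum_{z\in Y\setminus\{u_t,v_t\}}(A_{v_tz}-A_{u_tz})X_{t-1}(z).
\end{split}
\end{equation}
If $u_t$ and $v_t$ are on opposite sides, their gain is $X_{t-1}(u_t)Q_t$. We swap them when $U_t\le\varphi(X_{t-1}(u_t)Q_t)$, where the $U_t$ are independent and uniform in $(0,1)$. The \emph{record} at time $t$ is $\Rcal_t=(Q_s,U_s)_{s\le t}$. It determines $X_0,\ldots,X_t$ without reference to the types. Note that $\xi$ and $\xi'$ play symmetric roles.

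For $w\in W$ and $\theta\in[-1,1]$, let $\Pp^w_\theta$ be the law obtained by making each edge $wz$ with $z\in Y\setminus\{w\}$ present with probability $q+\theta\delta\sigma_z$. The other types, the other edges inside $Y$ and the variables $\xi,\xi',\xi'',U_t$ keep their laws, and the process is defined through the second line of~\eqref{eq:Q}. Thus $\Pp^w_{\pm1}$ is the law conditional on $\sigma_w=\pm1$. We drop the superscript when $w$ is clear, and we set
\[
\Mb^w_t=\max_{s\le t}\Big|\sum_{z\ne w}\sigma_zX_s(z)\Big| .
\]
A \emph{$(w,t)$-observable} is a function with values in $[0,1]$ of $(\sigma_z)_{z\ne w}$, $\Rcal_t$ and $\xi'$. It may depend on $\xi$ only through the record.

\subsection{A differentiation formula}
Let $e_s\in\{0,1\}^W$ be the indicator of the component of $v_s$ in the forest $H$ with the edge $u_sv_s$ deleted. Then
\begin{equation}\label{eq:dual}
\ip{\chi_{s'}}{e_s}=1_{s=s'}\qquad\mbox{and}\qquad\|e_s\|_1\le\log n .
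\end{equation}
We also define
\[
\zeta_y=\frac{\xi_y-\kappa p}{\kappa p(1-p)}\quad(y\in W),\qquad S_s=\ip{e_s}{\zeta},\qquad M'_s=\sum_{z\ne u_s,v_s}\sigma_zX_{s-1}(z).
\]
Call $\xi$ \emph{typical} if $|\xi_y-\kappa p|\le\sqrt d\log^2n$ for all $y\in W$. By~\eqref{eq:bern} this fails with negligible probability. For typical $\xi$, all $\zeta_y$ and $S_s$ are $\Ot(d^{-1/2})$, and they are always bounded by a power of $n$.

\begin{lemma}\label{lem:diff}
Let $w\in W$ and $t\le N$. There are functions $f_z\in[-1,1]$ of $\Rcal_t$ and $\xi$ alone, for $z\in W\setminus\{w\}$, such that the following holds with $\Psi_{w,t}=\sum_z\sigma_zf_z$. For every $(w,t)$-observable $F$ and all $\theta\in[-1,1]$,
\[
\frac{\mathrm d}{\mathrm d\theta}\E_\theta F=\delta\,\E_\theta\Big[F\sum_{s\le t}\chi_s(w)M'_sS_s\Big]+\Ot\Big(\frac\delta d\Big)\E_\theta\big[F\,|\Psi_{w,t}|\big]+o\Big(\frac{\delta L_0}{\sqrt d}\Big)\E_\theta F+\negl .
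\]
\end{lemma}
\begin{proof}
It is enough to prove the formula conditionally on $(\sigma_z)_{z\ne w}$. By Russo's formula,
\begin{equation}\label{eq:russo}
\frac{\mathrm d}{\mathrm d\theta}\E_\theta F=\delta\sum_{z\in Y\setminus\{w\}}\sigma_z\Delta_z,\qquad \Delta_z=\E_\theta[F\mid A_{wz}=1]-\E_\theta[F\mid A_{wz}=0].
\end{equation}

\emph{Cancelling an edge.} Fix $z\in Y\setminus\{w\}$. The coefficient of $A_{wz}$ in $Q_s$ is
\[
c_s(z)=\begin{cases}0&\mbox{if }\{u_s,v_s\}=\{w,z\},\\ \chi_s(w)X_{s-1}(z)+\chi_s(z)X_{s-1}(w)&\mbox{otherwise.}\end{cases}
\]
Put $a_z=\sum_{s\le t}c_s(z)e_s\in\mathbb Z^W$. This is a function of $\Rcal_t$, and $\|a_z\|_1\le2\log^2n$. By~\eqref{eq:dual}, we have $\ip{\chi_s}{a_z}=c_s(z)$ for all $s\le t$.

Fix all the random variables except $A_{wz}$ and $\xi$, and write $\Rcal_t(i,\xi)$ for the record when $A_{wz}=i$. By~\eqref{eq:Q}, this makes sense for every $\xi\in\mathbb Z^W$. We claim that
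\[
\Rcal_t(0,\xi+a_z)=\Rcal_t(1,\xi),\qquad\mbox{where $a_z$ is computed from }\Rcal_t(1,\xi).
\]
Indeed, if the two records agree before step $s\le t$, then they give the same $X_{s-1}$, and the two values of $Q_s$ differ by $\ip{\chi_s}{a_z}-c_s(z)=0$. In the same way $\Rcal_t(1,\xi-a_z)=\Rcal_t(0,\xi)$, where $a_z$ is computed from $\Rcal_t(0,\xi)$. So the two shifts are mutually inverse bijections of $\mathbb Z^W$, and they preserve the value of $F$.

Let $\rho$ be the probability mass function of the vector $\xi$. Set $R^\pm_z=\rho(\xi\pm a_z)/\rho(\xi)$ if $\xi$ is typical, and $R^\pm_z=1$ otherwise. Changing variables in one term of $\Delta_z$, or in the other, gives
\begin{equation}\label{eq:two}
\Delta_z=\E_\theta[F\,(R_z^--1)\mid A_{wz}=0]+\negl=\E_\theta[F\,(1-R_z^+)\mid A_{wz}=1]+\negl .
\end{equation}
Here we used that the points within distance $2\log^2n$ of an atypical point have negligible total mass.

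\emph{Expanding the ratios.} For $|j-\kappa p|\le2\sqrt d\log^2n$ we have
\[
\frac{\Pp(\xi_y=j-1)}{\Pp(\xi_y=j)}=\frac{j(1-p)}{(\kappa-j+1)p}=1+\frac{j-\kappa p}{\kappa p(1-p)}+\Ot(1/d).
\]
For typical $\xi$, a product of at most $2\log^2n$ such ratios or their inverses yields $R_z^\mp=1\pm\ip{a_z}{\zeta}+\Ot(1/d)$. Define $\psi_z=R_z^--1-\ip{a_z}{\zeta}$ for typical $\xi$, and $\psi_z=0$ otherwise. Then $|\psi_z|\le\psi$ for a deterministic $\psi=\Ot(1/d)$, and we let $f_z=\psi_z/\psi$. Moreover, $1-R^+_z=R^-_z-1+\Ot(1/d)$. Averaging the two expressions in~\eqref{eq:two} according to the law of $A_{wz}$, we obtain
\begin{equation}\label{eq:Delta}
\Delta_z=\E_\theta\Big[F\,\big(\ip{a_z}{\zeta}+\psi_z+\Ot(1/d)A_{wz}\big)\Big]+\negl .
\end{equation}

\emph{Summing over $z$.} We insert~\eqref{eq:Delta} into~\eqref{eq:russo} and take its three terms in reverse order. Outside an event of negligible probability, $w$ has at most $2p|Y|+\log^4n$ neighbours in $Y$. So the third terms add up to $\Ot(|Y|/n+1/d)=\Ot(1/\lambda)=o(L_0/\sqrt d)$. The second terms give
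\[
\sum_{z\in Y\setminus\{w\}}\sigma_z\psi_z=\psi\,\Psi_{w,t}+\Ot(\sqrt n/d)=\psi\,\Psi_{w,t}+o(L_0/\sqrt d).
\]
For the first terms, recall that the paired vertices contribute $0$ to $M'_s$. Hence
\[
\sum_{z\in Y\setminus\{w\}}\sigma_z\ip{a_z}{\zeta}=\sum_{s\le t}\chi_s(w)M'_sS_s+\sum_{s\le t:\ \chi_s(w)=0}X_{s-1}(w)(\sigma_{v_s}-\sigma_{u_s})S_s .
\]
The steps that contain $w$ split the last sum into at most $\log n$ fixed intervals, on each of which $X_{s-1}(w)$ is constant. The sum of $(\sigma_{v_s}-\sigma_{u_s})S_s$ over one interval equals $\sum_{y\in W}\alpha_y\zeta_y$, with fixed coefficients $|\alpha_y|\le2\log n$. Apply~\eqref{eq:bern} to the Bernoulli summands of the $\xi_y$. Outside an event of negligible probability, all these sums are $\Ot(\sqrt{N/d})=\Ot(\lambda^{-1/2}L_0/\sqrt d)$. Their total is therefore $o(L_0/\sqrt d)$, which completes the proof.
\end{proof}

\section{The overlap during the first $N$ steps}\label{sec:growth}

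\subsection{The record says little about the types}
Fix $t\le N$. We say that $\Pcal_t(L,b,\eta)$ holds if, for every $w\in W$ and every $(w,t)$-observable $F$ that vanishes when $\Mb^w_t>L$, we have
\[
\E^w_{1}F\le(1+b)\E^w_{-1}F+\eta\qquad\mbox{and}\qquad\E^w_{-1}F\le(1+b)\E^w_{1}F+\eta .
\]
This property forces cancellation in sums of types, even if the weights depend on the record. Let $m=\lfloor L_0/\log^2n\rfloor$.

\begin{lemma}\label{lem:switch}
Suppose that $\Pcal_t(L,b,\eta)$ holds. Let $W'\subseteq W$, and let $g_z\in[-1,1]$, for $z\in W'$, be functions of $\Rcal_t$ and $\xi'$. If $K\ge\max\{4b|W'|,L_0/100\}$, then
\[
\Pp\Big(\Mb_t\le L-3m,\ \Big|\sum_{z\in W'}\sigma_zg_z\Big|\ge K\Big)\le n^2\eta+\negl .
\]
The same is true if the $g_z$ are functions of $\Rcal_t$ and $\xi$.
\end{lemma}
\begin{proof}
We may assume that $K\le|W'|$. Let $I^+$ and $I^-$ be the sums of the positive and of the negative parts of the numbers $\sigma_zg_z$. For $0\le j\le m$, set
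\[
\Ev_j=\{\Mb_t\le L-3m+2j,\ I^+-I^-\ge K-2j\},\qquad h_j=\E[1_{\Ev_j}I^+].
\]
Let $j<m$, $w\in W'$ and $\tau\in\{-1,1\}$. The function $1_{\Ev_j}(\sigma_wg_w)^+$, with $\tau$ substituted for $\sigma_w$, is a $(w,t)$-observable $F$ that vanishes when $\Mb^w_t>L$. If $\Rcal_t$ and $\xi'$ are held fixed, then reversing $\sigma_w$ changes each of $\Mb_t$ and $I^+-I^-$ by at most $2$. Hence $F\le1_{\Ev_{j+1}}(\sigma_wg_w)^-$ when $\sigma_w=-\tau$. We apply $\Pcal_t(L,b,\eta)$, average over $\tau$ and sum over $w$, to get
\[
h_j\le(1+b)\,\E[1_{\Ev_{j+1}}I^-]+|W'|\eta .
\]
As $2m\le K/2$, on $\Ev_{j+1}$ we have $I^-\le I^+-K/2\le(1-K/(2|W'|))I^+$. Since $b\le K/(4|W'|)$, it follows that $h_j\le e^{-K/(4|W'|)}h_{j+1}+|W'|\eta$. Therefore
\[
\Pp(\Ev_0)\le h_0\le n\,e^{-mK/(4|W'|)}+m|W'|\eta .
\]
The first term is negligible, because $mK/|W'|=\Omega(\lambda/\log^6n)$. Replacing $g_z$ by $-g_z$ bounds the other tail. The last assertion follows from the symmetry between $\xi$ and $\xi'$.
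\end{proof}

The remainder $\Psi_{w,t}$ in Lemma~\ref{lem:diff} is a sum of this kind. So the two lemmas can be applied in turn, each improving the input of the other. Let $L_*=n\lambda^{-5/4}$, so that $\delta L_*/\sqrt d=\lambda^{-1/4}$.

\begin{lemma}\label{lem:boot}
Let $t\le N$ and $L\ge L_0$.
\begin{enumerate}
\item[(a)] For all $w\in W$ and $\theta\in[-1,1]$, outside an event of negligible $\Pp^w_\theta$-probability, $\Mb^w_t\le L$ implies that $|\Psi_{w,t}|=\Ot(\lambda^{1/4}L)$.
\item[(b)] If $L\le L_*$, then $\Pcal_t(2L,b,\eta)$ holds with $b=\Ot(\delta L/\sqrt d)$ and a negligible $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We always have $|\Psi_{w,t}|<2N=\Ot(\lambda^{1/4}L_*)$, which proves (a) for $L>L_*$. Assume from now on that $L\le L_*$.

Let $F$ be a $(w,t)$-observable that vanishes when $\Mb^w_t>3L$. At most $\log n$ steps $s\le t$ contain $w$, and each of them has $|M'_s|\le\Mb^w_t+1$. So Lemma~\ref{lem:diff} gives
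\begin{equation}\label{eq:gron}
\Big|\frac{\mathrm d}{\mathrm d\theta}\E_\theta F\Big|\le\ell\,\frac{\delta L}{\sqrt d}\,\E_\theta F+\ell\,\frac\delta d\,\E_\theta\big[F\,|\Psi_{w,t}|\big]+\negl,
\end{equation}
where $\ell=\Ot(1)$ is fixed for the rest of the proof. Write $\beta(K)=\ell\delta L/\sqrt d+\ell\delta K/d$. Then $\beta(2N)=\Ot(\lambda^{-1/4}+d^{-1/2})=o(1)$, and Gr\"onwall's inequality yields
\begin{equation}\label{eq:crude}
\E_\theta F\le2\,\E_1F+\negl\qquad\mbox{for all }\theta\in[-1,1].
\end{equation}
By symmetry, \eqref{eq:crude} also holds if $F$ depends on $\xi$ in place of $\xi'$.

Let $I=\lceil\log n\rceil$. For $0\le i\le I$ define $L^{(i)}=3L-4im\ge2L$, and let
\[
K_0=2N,\qquad K_{i+1}=\min\{2N,\ L+24N\beta(K_i)\}.
\]
Consider
\[
\eta_i=\sup_{w,\theta}\ \Pp^w_\theta\big(\Mb^w_t\le L^{(i)},\ |\Psi_{w,t}|\ge K_i\big).
\]
We have $\eta_0=0$. If $F$ vanishes when $\Mb^w_t>L^{(i)}$, then $\E_\theta[F|\Psi_{w,t}|]\le K_i\E_\theta F+2N\eta_i$. So the right-hand side of~\eqref{eq:gron} is at most $\beta(K_i)\E_\theta F+o(1)\eta_i+\negl$. Integrating over $[-1,1]$, we see that
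\begin{equation}\label{eq:Pi}
\Pcal_t\big(L^{(i)},\,3\beta(K_i),\,\eta_i+\negl\big)\quad\mbox{holds.}
\end{equation}
If $K_{i+1}=2N$, then $\eta_{i+1}=0$. Otherwise, Lemma~\ref{lem:switch} shows that for every $w$
\[
\Pp\big(\Mb^w_t\le L^{(i+1)},\ |\Psi_{w,t}|\ge K_{i+1}\big)\le n^2\eta_i+\negl .
\]
This event is determined by $(\sigma_z)_{z\ne w}$, $\Rcal_t$ and $\xi$. Passing from $\Pp$ to $\Pp^w_1$ costs a factor of at most $2$, and~\eqref{eq:crude} takes us from $\Pp^w_1$ to $\Pp^w_\theta$. Thus $\eta_{i+1}\le4n^2\eta_i+\negl$, where the last term does not depend on $i$. It follows that $\eta_I$ is negligible.

Finally, $24N\ell\delta/\sqrt d=\Ot(1)$ and $24N\ell\delta/d=\Ot(d^{-1/2})\le1/e$. Hence $K_{i+1}\le\Ot(L)+K_i/e$ uniformly in $i$, and so $K_I=\Ot(L)$. This proves (a), and (b) is~\eqref{eq:Pi} for $i=I$.
\end{proof}

We can now bound the contribution of $W_2$ to the change in the overlap, which is
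\[
B_t=\sum_{z\in W_2}\sigma_z\big(X_t(z)-X_0(z)\big).
\]

\begin{corollary}\label{cor:repeat}
Outside an event of negligible probability, $|B_t|\le\max\{\Mb_t,L_0\}/20$ for all $t\le N$.
\end{corollary}
\begin{proof}
By a union bound, it suffices to show that $\Pp(\Mb_t\le L,\ |B_t|\ge L/40)$ is negligible for each $t$ and each $L=2^iL_0$, $i\ge0$. If $L>L_*$, the event is empty, since $|B_t|\le2|W_2|=\Ot(n/\lambda^2)$. If $L\le L_*$, take $b$ from Lemma~\ref{lem:boot}(b). Then $b|W_2|=\Ot(L/\lambda)=o(L)$. So Lemma~\ref{lem:switch} applies with $2L$ in place of $L$, and with $W'=W_2$, $g_z=(X_t(z)-X_0(z))/2$ and $K=L/80$.
\end{proof}

\subsection{Estimating the drift at a fresh step}
Call a vertex \emph{hidden at time $t$} if it belongs to a fresh step $s>t$. Let $\Fcal_t$ be generated by $\Rcal_t$ and the types of the vertices that are not hidden at time $t$. Let $\Mh_t$ be the sum of $\sigma_zX_t(z)$ over these vertices, which is $\Fcal_t$-measurable. Hidden vertices have not moved, so $M_t-\Mh_t$ is a sum of at most $2N$ independent uniform signs. Thus, outside an event of negligible probability,
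\begin{equation}\label{eq:hidden}
|M_t-\Mh_t|\le\sqrt N\log^2n=o(L_0)\qquad\mbox{for all }t\le N.
\end{equation}
The same holds under $\Pp^w_\theta$ if the term of $w$ is left out.

\begin{lemma}\label{lem:drift}
There is a constant $c>0$ such that, outside an event of negligible probability, the following holds for every fresh step $s$. If
\begin{equation}\label{eq:hyp}
L_0/2\le\Mh_{s-1}\le2L_1\qquad\mbox{and}\qquad\max_{t<s}|\Mh_t|\le2\Mh_{s-1},
\end{equation}
then $\E[M_s-M_{s-1}\mid\Fcal_{s-1}]\ge c\,(\lambda/n)\,\Mh_{s-1}$.
\end{lemma}
\begin{proof}
Fix $s$ and $L\in[L_0/2,2L_1]$, and put $\mu=\delta L/\sqrt d=\lambda L/n$. Note that $1/n\le\mu\le2C_1$. Let $\Ev\in\Fcal_{s-1}$ be any event on which~\eqref{eq:hyp} holds and $L\le\Mh_{s-1}\le2L$. We will show that for some constant $c>0$
\begin{equation}\label{eq:drift}
\E[(M_s-M_{s-1})1_\Ev]\ge4c\mu\,\Pp(\Ev)-\negl .
\end{equation}
This is enough. Indeed, let $\Ev$ be the largest such event on which the conditional drift is below $2c\mu$. Then~\eqref{eq:drift} shows that $\Pp(\Ev)$ is negligible, and we sum over $s$ and over $L=2^{i-1}L_0$.

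Write $u=u_s$ and $v=v_s$. Exchanging their names if necessary, assume that $X_0(u)=1$. The swap is then the event $\Acal=\{U_s\le\varphi(Q_s)\}$, and $M_s-M_{s-1}=2(\sigma_v-\sigma_u)1_\Acal$. For $w\in\{u,v\}$, both $1_\Ev$ and $1_{\Ev\cap\Acal}$ are $(w,s)$-observables, and
\begin{equation}\label{eq:integral}
\E[(M_s-M_{s-1})1_\Ev]=\sum_{w\in\{u,v\}}\chi_s(w)\int_{-1}^1\frac{\mathrm d}{\mathrm d\theta}\Pp^w_\theta(\Ev\cap\Acal)\,\mathrm d\theta .
\end{equation}

Fix $w\in\{u,v\}$. By~\eqref{eq:hidden}, on $\Ev$ we have $L/2\le M'_s\le3L$ and $\Mb^w_s\le5L$, apart from an event of negligible probability. So Lemma~\ref{lem:boot}(a) allows us to replace $|\Psi_{w,s}|$ in Lemma~\ref{lem:diff} by $\Ot(\lambda^{1/4}L)$, and $\Ot(\lambda^{1/4}L\delta/d)=o(\mu)$. The only step that contains $w$ is $s$, and $S_s=\zeta_v$. Thus every $(w,s)$-observable $F\le1_\Ev$ satisfies
\begin{equation}\label{eq:freshdiff}
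\chi_s(w)\frac{\mathrm d}{\mathrm d\theta}\E_\theta F=\delta\,\E_\theta[FM'_s\zeta_v]+o(\mu)\Pp_\theta(\Ev)+\negl .
\end{equation}
Let $Q'=Q_s-(\xi_v-\kappa p)$. The variable $\xi_v$ appears in no earlier step, so it is independent of $(1_\Ev,M'_s,Q')$. In particular, the first term in~\eqref{eq:freshdiff} vanishes for $F=1_\Ev$. Hence $\Pp_\theta(\Ev)=(1+o(1))\Pp(\Ev)+\negl$ for all $\theta$.

\begin{claim}\label{clm:bounded}
There are constants $C_2>0$ and $c_1\in(0,1)$ such that for all $\theta\in[1-c_1,1]$
\[
\Pp_\theta\big(\Ev,\ |Q'|\le2C_2\sqrt d\,\big)\ge\Pp(\Ev)/2-\negl .
\]
\end{claim}
\begin{proof}
First let $\theta=1$, so that we may work with the original graph, and condition on all types. At least $n/5$ vertices $z\notin W$ have the same type and side as $u$. Exchanging the labels of $u$ and such a $z$ preserves the law of the graph, the record $\Rcal_{s-1}$ and $\|Z\|$. It also exchanges the entries of $AX_{s-1}$ at $u$ and $z$. Let $\Ev'=\Ev\cap\{\|Z\|\le C_0\sqrt d,\ |M_{s-1}|\le3L\}$, which differs from $\Ev$ by an event of negligible probability. On $\Ev'$ we have $\|AX_{s-1}\|_2^2=O(dn)$, by~\eqref{eq:field}. Hence
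\[
\E_1\big[1_{\Ev'}(AX_{s-1})_u^2\big]\le\frac5n\,\E_1\big[1_{\Ev'}\|AX_{s-1}\|_2^2\big]=O(d)\,\Pp(\Ev),
\]
and the same holds for $v$. As $|Q_s|\le|(AX_{s-1})_u|+|(AX_{s-1})_v|+2$, for a large constant $C_2$ we get
\[
\Pp_1\big(\Ev,\ |Q_s|>C_2\sqrt d\,\big)\le0.1\,\Pp(\Ev)+\negl .
\]
By~\eqref{eq:freshdiff} and $\E|\zeta_v|=O(d^{-1/2})$, the derivative in $\theta$ of the probability of this event is $O(\mu)\Pp(\Ev)+\negl$. As $\mu=O(1)$, this probability is at most $0.2\,\Pp(\Ev)+\negl$ for $\theta\ge1-c_1$, if $c_1$ is small. Finally, $\Pp(|\xi_v-\kappa p|>C_2\sqrt d)\le0.1$ by Chebyshev's inequality, and $\xi_v$ is independent of $\Ev$.
\end{proof}

Now take $F=1_{\Ev\cap\Acal}$ in~\eqref{eq:freshdiff}. Averaging over $\xi_v$ and $U_s$, the first term becomes $\delta\,\E_\theta[1_\Ev M'_s\,g(Q')]$, where
\[
g(y)=\E[\varphi(\xi_v-\kappa p+y)\,\zeta_v]=\frac{\E\big[\big(\varphi(\xi_v-\kappa p+y)-\varphi(\tilde\xi-\kappa p+y)\big)(\xi_v-\tilde\xi)\big]}{2\kappa p(1-p)}
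\]
and $\tilde\xi$ is an independent copy of $\xi_v$. The integrand on the right is non-negative, because $\varphi$ is non-decreasing. By~\eqref{eq:phi} and $T\le\sqrt d$, we have $\varphi(\gamma)-\varphi(\gamma')\ge1/4$ whenever $\gamma\ge\sqrt d$ and $\gamma'\le-\sqrt d$. By the central limit theorem, with probability bounded away from $0$ both $\xi_v-\kappa p$ and $\kappa p-\tilde\xi$ exceed $(2C_2+1)\sqrt d$. So $g(y)=\Omega(d^{-1/2})$ for $|y|\le2C_2\sqrt d$.

Consequently, the first term in~\eqref{eq:freshdiff} is at least $-\negl$ for every $\theta$. By Claim~\ref{clm:bounded}, it is at least $\Omega(\mu)\Pp(\Ev)-\negl$ for $\theta\ge1-c_1$. Substituting these bounds into~\eqref{eq:integral} gives~\eqref{eq:drift}.
\end{proof}

\subsection{The growth of the overlap}
\begin{proof}[Proof of Lemma~\ref{lem:escape}]
We prove~\eqref{eq:goal}. Let
\[
D_t=M_0+\sum_{s\le t,\ s\ \mathrm{fresh}}\E[M_s-M_{s-1}\mid\Fcal_{s-1}].
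\]
Then $M_t-B_t-D_t$ is a martingale with respect to $(\Fcal_t)$, with increments bounded by $8$. Outside an event of negligible probability, its absolute value is at most $\sqrt N\log^2n=o(L_0)$ for all $t\le N$, and~\eqref{eq:hidden} and the conclusions of Corollary~\ref{cor:repeat} and Lemma~\ref{lem:drift} all hold. Assume this, and suppose that $M_0\ge L_0$ and $\Mb_N<L_1$. We derive a contradiction.

Since $\Mb_t\ge L_0$, we have $|M_t-D_t|\le\Mb_t/15$ for all $t\le N$. Suppose that $D_0\le D_1\le\cdots\le D_t$, which is true for $t=0$. Then $\Mb_t\le D_t+\Mb_t/15$, and so
\[
\tfrac{13}{14}D_t\le M_t\le\Mb_t\le\tfrac{15}{14}D_t .
\]
Together with~\eqref{eq:hidden}, this shows that $\Mh_t\ge0.9D_t$ and that~\eqref{eq:hyp} holds for $s=t+1$. If step $t+1$ is fresh, then $D_{t+1}\ge(1+0.9c\lambda/n)D_t$. If it is not, then $D_{t+1}=D_t$. By induction and Claim~\ref{clm:forest},
\[
M_N\ge\tfrac{13}{14}L_0(1+0.9c\lambda/n)^{N/3}=\exp(\Omega(\log^2n)),
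\]
which is impossible since $M_N\le n$.
\end{proof}

\section{After the first $N$ steps}\label{sec:after}

We return to a fixed bisection $\sigma$. By~\eqref{eq:spec} and~\eqref{eq:bern}, with probability at least $1-e^{-d}-2ne^{-\Omega(\lambda^2)}$ the graph satisfies
\begin{equation}\label{eq:good}
\|Z\|\le C_0\sqrt d\qquad\mbox{and}\qquad\|Z\sigma\|_\infty\le\delta n/10 .
\end{equation}
In this section we fix such a graph, so that $(X_t)$ is a Markov chain. The statements below hold for every starting bisection in the given range. It therefore does not matter that the bisection provided by Lemma~\ref{lem:escape} depends on the graph.

For a bisection $x$ with overlap $M=\ip x\sigma$, let $k(x)=(n-|M|)/4$. Replacing $\sigma$ by $-\sigma$ if necessary, we assume that $M\ge0$ whenever we consider a single bisection. Call $u$ \emph{misplaced} if $x(u)\ne\sigma_u$. Each side has $k(x)$ misplaced vertices. Swapping two misplaced vertices increases $M$ by $4$, swapping two correctly placed ones decreases it by $4$, and other swaps leave it unchanged. By~\eqref{eq:field}, if $x(u)=1$ and $x(v)=-1$, the gain of this pair is
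\begin{equation}\label{eq:gain}
\delta M(\sigma_v-\sigma_u)+(Zx)_v-(Zx)_u+2(p-A_{uv}).
\end{equation}

\begin{lemma}\label{lem:middle}
From any bisection with $|M|\ge L_1$, a.a.s. the process reaches a bisection with $k\le n/100$ within $n^2$ steps.
\end{lemma}
\begin{proof}
Let $x$ satisfy $M\ge L_1/2$ and $k(x)>n/100$, so that $\delta M\ge C_1\sqrt d/2$. The number of vertices $u$ with $|(Zx)_u|>\delta M/4$ is at most $16C_0^2dn/(\delta M)^2\le10^{-6}n$. Among the other vertices, \eqref{eq:gain} shows that two misplaced vertices have gain at least $\delta M$, and two correctly placed ones have gain at most $-\delta M$. So in one step $M$ increases with probability at least $(10^{-2}-10^{-6})^2\ge9\cdot10^{-5}$. It decreases with probability at most $2\cdot10^{-6}+e^{-C_1/2}\le10^{-5}$. By comparison with a biased random walk, the process leaves this range of bisections in expected time $O(n)$. The probability that it does so by falling below $L_1/2$ is at most $9^{-L_1/8}=o(1)$.
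\end{proof}

Close to $\pm\sigma$ we measure progress by $\Phi(x)=\cut(x)-\cut(\sigma)$. Call a swap \emph{strong} if its gain is at least $\delta n/2$.

\begin{claim}\label{clm:energy}
Every bisection satisfies $\frac34\delta nk(x)\le\Phi(x)\le\frac94\delta nk(x)$. If $k(x)\le n/8$, then a step from $x$ makes a strong swap with probability at least $k(x)^2/(4n^2)$.
\end{claim}
\begin{proof}
Write $k=k(x)$ and $y=x-\sigma$, so that $\|y\|_1=4k$ and $\|y\|_2^2=8k$. By~\eqref{eq:field},
\[
\Phi(x)=\tfrac14(\sigma^TA\sigma-x^TAx)=\delta k(n+M)-\tfrac14(2y^TZ\sigma+y^TZy).
\]
By~\eqref{eq:good}, the last bracket has absolute value at most $0.8\delta nk+8C_0\sqrt d\,k\le\delta nk$. This gives the first assertion.

For the second, $|(Zy)_u|>\delta n/10$ holds for at most $800C_0^2k/\lambda^2\le k/2$ vertices. So each side has at least $k/2$ misplaced vertices with $|(Zx)_u|\le\delta n/5$. As $M\ge n/2$, two such vertices on opposite sides have gain at least $\delta n-2\delta n/5-2\ge\delta n/2$. Each of these pairs is proposed and swapped with probability at least $1/n^2$.
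\end{proof}

\begin{claim}\label{clm:few}
Start the process at $x$, where $k(x)=k_0\ge1$, and let $J_t$ be the number of strong swaps by time $t$. With probability $1-O(n^{-2})$, we have $k(X_t)\le4k_0$ and $J_t\le10k_0$ for all $t\le n^3$.
\end{claim}
\begin{proof}
Since $T\log n=o(\delta n)$, by Claim~\ref{clm:energy} it suffices to show that with this probability
\begin{equation}\label{eq:budget}
\Phi(X_t)+J_t\,\delta n/4\le\Phi(x)+(3k(X_t)+5)\,T\log n\qquad\mbox{for all }t\le n^3 .
\end{equation}
For $T=0$ this always holds, because the cut never increases.

Let $T>0$, and let $P$ be the transition matrix. By~\eqref{eq:phi}, $P(y,y')e^{(\Phi(y')-\Phi(y))/T}=P(y',y)$ for all bisections $y,y'$. Define $\widetilde P(y',y)=e^{\delta n/(4T)}P(y',y)$ if $\Phi(y)-\Phi(y')\ge\delta n/2$, and $\widetilde P(y',y)=P(y',y)$ otherwise. A swap that raises the cut by at least $\delta n/2$ is accepted with probability at most $e^{-\delta n/(2T)}$. So the row sums of $\widetilde P$ are at most $1+e^{-\lambda/4}\le1+n^{-3}$. Put $\Lambda_t=\exp\big((\Phi(X_t)-\Phi(x)+J_t\delta n/4)/T\big)$. Reversing every path from $x$ to a bisection $x'$, we get
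\[
\E[\Lambda_t1_{X_t=x'}]=\widetilde P^{\,t}(x',x)\le3\qquad\mbox{for }t\le n^3.
\]
At most $2n^{2k}$ bisections $x'$ have $k(x')=k$, and hence $\E[\Lambda_tn^{-3k(X_t)}]\le7$. By Markov's inequality, the inequality in~\eqref{eq:budget} fails at a given $t$ with probability at most $7n^{-5}$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\omega\le\log n$, and it is enough to prove a bound of $O(\omega n^2)$ steps. A.a.s. the graph satisfies~\eqref{eq:good}, and then $\pm\sigma$ are the only minimum bisections, by Claim~\ref{clm:energy}. By Lemmas~\ref{lem:escape} and~\ref{lem:middle} and the strong Markov property, a.a.s. the process reaches a bisection with $k\le n/100$ within $N+n^2$ steps.

Suppose that the process is at a bisection with $k=k_0\in[1,n/100]$, and run it for $t_0=\lceil\omega n^2/\sqrt{k_0}\rceil$ steps. While $k_0/2<k\le4k_0$, each step makes a strong swap with probability at least $k_0^2/(16n^2)$. By Claim~\ref{clm:few} and~\eqref{eq:bern}, the probability that $k$ stays above $k_0/2$ throughout is at most
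\[
O(n^{-2})+\Pp\Big(\bin\big(t_0,k_0^2/(16n^2)\big)\le10k_0\Big)\le O(n^{-2})+\exp\big(-\Omega(\omega k_0^{3/2})\big).
\]
We apply this bound anew each time $k$ has halved. After $O(\log n)$ stages we have $k=0$, and the failure probabilities sum to $o(1)$. The successive values of $k_0$ decrease geometrically, so the lengths of the stages sum to $O(\omega n^2)$.
\end{proof}

\section{Concluding remarks and open questions}

We have shown that hill-climbing from a random start finds the planted bisection within a polylogarithmic factor of the information-theoretic threshold, at every density bounded away from $1$. As in majority dynamics, the outcome is driven by the imbalance of order $\sqrt n$ in the initial state, and most of the work lies in the first steps.

We made no attempt to optimise $C$. Our argument needs the overlap to become large before most vertices have been proposed. Since it grows at a rate of order $\lambda/n$ per step, an argument of this kind cannot go below $\lambda\approx\log n$. Does hill-climbing still succeed when $\lambda$ is a large multiple of $\sqrt{\log n}$, or is it trapped in a local minimum first?

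It would also be interesting to treat partitions into three or more classes, where the overlap becomes a matrix. Another question concerns steepest descent and the Kernighan--Lin algorithm. There the pairs are chosen by inspecting the graph, whereas Lemma~\ref{lem:diff} relies on the proposals being independent of it.

\begin{thebibliography}{99}
\bibitem{ABH} E. Abbe, A. S. Bandeira and G. Hall, Exact recovery in the stochastic block model, \emph{IEEE Trans. Inform. Theory} 62 (2016), 471--487.
\bibitem{BvH} A. S. Bandeira and R. van Handel, Sharp nonasymptotic bounds on the norm of random matrices with independent entries, \emph{Ann. Probab.} 44 (2016), 2479--2506.
\bibitem{BBD} R. Bauerschmidt, T. Bodineau and B. Dagallier, Kawasaki dynamics beyond the uniqueness threshold, arXiv:2310.04609.
\bibitem{Bop} R. B. Boppana, Eigenvalues and graph bisection: an average-case analysis, \emph{Proc. 28th FOCS} (1987), 280--285.
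\bibitem{BCLS} T. N. Bui, S. Chaudhuri, F. T. Leighton and M. Sipser, Graph bisection algorithms with good average case behavior, \emph{Combinatorica} 7 (1987), 171--191.
\bibitem{CI} T. Carson and R. Impagliazzo, Hill-climbing finds random planted bisections, \emph{Proc. 12th SODA} (2001), 903--909.
\bibitem{Cha} S. Chatterjee, Stein's method for concentration inequalities, \emph{Probab. Theory Related Fields} 138 (2007), 305--321.
\bibitem{CF} J. Chellig and N. Fountoulakis, Majority dynamics on random graphs: the multiple states case, arXiv:2311.09078.
\bibitem{CK} A. Condon and R. M. Karp, Algorithms for graph partitioning on the planted partition model, \emph{Random Structures Algorithms} 18 (2001), 116--140.
\bibitem{DF} M. E. Dyer and A. M. Frieze, The solution of some random NP-hard problems in polynomial expected time, \emph{J. Algorithms} 10 (1989), 451--489.
\bibitem{FKM} N. Fountoulakis, M. Kang and T. Makai, Resolution of a conjecture on majority dynamics: rapid stabilization in dense random graphs, \emph{Random Structures Algorithms} 57 (2020), 1134--1156.
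\bibitem{GS} G. Goel and A. Sah, Majority dynamics on sparse random graphs, arXiv:2609.14957.
\bibitem{JS93} M. Jerrum and G. B. Sorkin, Simulated annealing for graph bisection, \emph{Proc. 34th FOCS} (1993), 94--103.
\bibitem{JS98} M. Jerrum and G. B. Sorkin, The Metropolis algorithm for graph bisection, \emph{Discrete Appl. Math.} 82 (1998), 155--175.
\bibitem{JAMS} D. S. Johnson, C. R. Aragon, L. A. McGeoch and C. Schevon, Optimization by simulated annealing: an experimental evaluation; Part I, graph partitioning, \emph{Oper. Res.} 37 (1989), 865--892.
\bibitem{Juels} A. Juels, \emph{Topics in black-box combinatorial optimization}, PhD thesis, University of California, Berkeley, 1996.
\bibitem{KL} B. W. Kernighan and S. Lin, An efficient heuristic procedure for partitioning graphs, \emph{Bell System Tech. J.} 49 (1970), 291--307.
\bibitem{LMRRW} K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman and D. X. Wu, Locally stationary distributions: a framework for analyzing slow-mixing Markov chains, arXiv:2405.20849.
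\bibitem{MNS} E. Mossel, J. Neeman and A. Sly, Consistency thresholds for the planted bisection model, \emph{Electron. J. Probab.} 21 (2016).
\end{thebibliography}

\end{document}
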